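\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\def\1{\mathbf{1}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\eps{\varepsilon}
\def\CCS{{\sf CCS}}
\def\Sym{{\sf Sym}}
\def\Vol{{\sf Vol}}
\def\conv{{\sf conv}}
\def\Fr{{\sf Fr}}
\def\Cb{{\sf Cb}}
\def\Compa{{\sf Compa}}

\newtheorem{lem}{Lemma}
\newtheorem{defi}[lem]{Definition}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\begin{center}
{\LARGE\bf Around Sylvester's question in every dimension:\\[2mm]
the law of the number of vertices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $N^n_K$ be the number of vertices of the convex hull of $n$ independent uniform points in a convex body $K$ of $\R^d$. Blaschke (1917) and Groemer (1974) showed that its mean is largest for ellipsoids. We prove that its whole law is: for all $d\geq2$ and $d+2\leq k\leq n$, the probability $\PP(N^n_K\geq k)$ is maximal when $K$ is an ellipsoid, and only then. The domination also holds jointly with the volume of the hull. The main ingredient is an inequality of Brunn--Minkowski type: once the vertices on the contour of the hull are fixed, the measure of the configurations with at least $k$ vertices is a log-concave function of the upper and lower boundaries of the domain. It follows that Steiner symmetrization stochastically increases $N^n_K$.
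\end{abstract}

\section{Introduction}

\paragraph{Notations and convention.}
The dimension $d\geq2$ is fixed. We write $\CCS$ for the family of compact convex subsets of $\R^d$ with interior points, $B_d$ for the unit ball, $\Vol$ for Lebesgue measure and $\conv$ for the convex hull. A point $z=(x,y)\in\R^{d-1}\times\R$ has \emph{abscissa} $x=\pi(z)$ and \emph{ordinate} $y$. We abbreviate $(z_1,\dots,z_n)$ to $z[n]$ and $\{z_1,\dots,z_n\}$ to $z\{n\}$. A function $\phi\geq0$ on a convex set is \emph{log-concave} if $\phi((1-\lambda)p+\lambda q)\geq\phi(p)^{1-\lambda}\phi(q)^\lambda$ for all $p,q$ and $\lambda\in(0,1)$. \emph{Pr\'ekopa's theorem} \cite{Pre} says that if $\phi(p,q)$ is log-concave on a product of two Euclidean spaces, then $p\mapsto\int\phi(p,q)\,dq$ is log-concave.

\subsection{The new result}

For $K\in\CCS$ and $n\geq d+1$, let $Z_1,\dots,Z_n$ be independent and uniform in $K$. Let $N^n_K$ be the number of vertices of $\conv\,Z\{n\}$, and put
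\[
V^n_K:=\Vol(\conv\,Z\{n\})/\Vol(K),\qquad Q^{n,k}_K:=\PP(N^n_K\geq k).
\]
The law of $(N^n_K,V^n_K)$ is an affine invariant of $K$, and $Q^{n,k}_K=1$ for $k\leq d+1$. Sylvester's four point problem concerns the extrema of $Q^{4,4}_K$ in the plane. We determine the maximizers for all values of $d$, $n$ and $k$.

\begin{theo}\label{theo:main}
Let $d+2\leq k\leq n$. For every $K\in\CCS$,
\[
Q^{n,k}_K\leq Q^{n,k}_{B_d},
\]
with equality if and only if $K$ is an ellipsoid.
\end{theo}

In other words, $N^n_K$ is stochastically dominated by $N^n_{B_d}$, and ellipsoids maximize $\EE\,\varphi(N^n_K)$ for every non-decreasing $\varphi$. Any upper tail estimate for the ball therefore holds, with the same constants, in every convex body. In $\R^3$ the hull has a.s.\ $3N^n_K-6$ edges and $2N^n_K-4$ facets, so the whole $f$-vector is dominated. The volume can be taken into account at the same time.

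\begin{theo}\label{theo:joint}
For every $K\in\CCS$, $n\geq d+1$, $1\leq k\leq n$ and $v\geq0$,
\[
\PP\big(N^n_K\geq k,\ V^n_K\leq v\big)\leq\PP\big(N^n_{B_d}\geq k,\ V^n_{B_d}\leq v\big).
\]
\end{theo}

Call \emph{weight} a continuous, non-increasing, log-concave function $\psi:[0,\infty)\to(0,1]$, and set
\[
Q^{n,k}_K(\psi):=\EE\big[\1_{N^n_K\geq k}\,\psi(V^n_K)\big].
\]
A reader interested only in Theorem \ref{theo:main} may take $\psi=1$ throughout. Let $K^\Sym$ be the Steiner symmetral of $K$ with respect to $\{y=0\}$. Both theorems come from the next one.

\begin{theo}\label{theo:sym}
Let $K\in\CCS$, $n\geq d+1$ and $1\leq k\leq n$.\\
(a) For every weight $\psi$, $\ Q^{n,k}_K(\psi)\leq Q^{n,k}_{K^\Sym}(\psi)$.\\
(b) If $k\geq d+2$ and $Q^{n,k}_K=Q^{n,k}_{K^\Sym}$, then the midpoints of the vertical chords of $K$ lie in a hyperplane.
\end{theo}

\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:joint}]
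We use two classical facts \cite[Sections 10.2 and 10.3]{Sch}:\\
A. some sequence of iterated Steiner symmetrals of $K$ converges to a ball in the Hausdorff distance;\\
B. if the midpoints of each family of parallel chords of $K$ lie in a hyperplane, then $K$ is an ellipsoid.

By rotation, Theorem \ref{theo:sym} holds in every direction. Hausdorff convergence in $\CCS$ implies convergence in total variation of the uniform laws. So (a) and A give $Q^{n,k}_K(\psi)\leq Q^{n,k}_{B_d}(\psi)$. The choice $\psi=1$ is the inequality of Theorem \ref{theo:main}. The choice $\psi(s)=e^{-\lambda\max(s-v,0)}$ with $\lambda\to\infty$ gives Theorem \ref{theo:joint}. If $Q^{n,k}_K=Q^{n,k}_{B_d}$, no symmetrization of $K$ can increase $Q^{n,k}$ strictly, and $K$ is an ellipsoid by (b) and B. The converse is affine invariance.
\end{proof}

\subsection{Related results}

Blaschke \cite{Bla} proved that, in the plane, $Q^{4,4}_K$ is maximal for ellipses and minimal for triangles. Marckert \cite{Mar} obtained the same statement for $Q^{5,5}_K$ through a computer algebra calculation, and conjectured it for all $Q^{n,n}_K$; see also Marckert and Morin \cite{MM}, and B\'ar\'any \cite{Bar} for the asymptotics in $n$. The upper bound in this conjecture is the case $d=2$, $k=n$ of Theorem \ref{theo:main}.

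In higher dimension the classical results concern the volume. Groemer \cite{Gro1,Gro2} showed that ellipsoids minimize the moments of $V^n_K$. The stochastic form of this result, for which we refer to Paouris and Pivovarov \cite{PP}, is the case $k=1$ of Theorem \ref{theo:joint}. Volume and vertices are linked by the identities of Efron \cite{Efr} ($p=1$) and Buchta \cite{Bu1}:
\[
\EE\big[(V^n_K)^p\big]=\binom{n+p}{p}^{-1}\,\EE\binom{n+p-N^{n+p}_K}{p},\qquad p=1,2,\dots
\]
Through them, Groemer's theorem gives the inequality for $\EE N^n_K$ and the case $k=d+2$ of Theorem \ref{theo:main}. For larger $k$ they express $Q^{n,k}_K$ as an \emph{alternating} sum of moments, which cannot be compared term by term. In the other direction, they show that Theorem \ref{theo:main} implies Groemer's inequality for all integer moments. A recent account of these questions is given in \cite{BBF}.

We do not treat the minimization of $Q^{n,k}_K$, apart from a planar variant in Section \ref{sec:floor}. That simplices minimize $Q^{d+2,d+2}_K$ is the well known simplex conjecture. The same statement for $Q^{d+3,d+2}_K$ is the sharp bound on the isotropic constant, announced in \cite{OAI}.

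Several ideas used below have a history. Moving chords at constant speed goes back to Rogers and Shephard \cite{RS}, and was applied to Sylvester's problem in \cite{CCG}. Combs, and the device of shortening their teeth until a random point is met, are taken from \cite{Mar}. Deducing the log-concavity of a function from that of its partial derivatives is in the spirit of Alexandrov's proof of the Alexandrov--Fenchel inequality and of the theory of Lorentzian polynomials \cite{BH}. Our functions are not polynomials, and we use instead a cut in equal proportions, as in the proof of the Brunn--Minkowski inequality by Hadwiger and Ohmann \cite{HO}.

\subsection{Content of the paper}

Section \ref{sec:prel} makes two reductions. We first condition on the abscissas which are vertices of the projected hull. Unlike in \cite{Mar}, the other abscissas remain random, so that the other points are still identically distributed. Theorem \ref{theo:sym}(a) then follows from a log-concavity statement, Proposition \ref{pro:lc}. Next we put the free points on a comb, and count a point as soon as it is within $\eps$ of the boundary of the hull. This leads to Proposition \ref{pro:comb}.

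Section \ref{sec:lc} proves that proposition by induction on the number of free points. Thanks to the tolerance $\eps$, the function under study has an explicit log-concave formula on an open set of combs with short teeth. Its derivative along a tooth is a function of the same kind with one free point less, and this allows us to carry log-concavity from short teeth to arbitrary ones. Section \ref{sec:eq} proves Theorem \ref{theo:sym}(b), and Section \ref{sec:floor} gives a further application of Proposition \ref{pro:lc}.

\section{Proof of Theorem \ref{theo:sym}: preliminaries}\label{sec:prel}

A weight $\psi$ is fixed, and we assume without loss of generality that $\Vol(K)=1$.

\subsection{Fibration over the extreme abscissas}

\begin{defi}\label{def:br}
Let $A$ be a finite tuple of points of $\R^d$, called pins, and $C$ a compact convex set. For integers $r\geq0$ and $j\leq r$, set
\[
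\langle A;C\rangle_{r,j}:=\int_{C^r}\1\{\text{at least $j$ of the $z_i$ are vertices of }P\}\;\psi(\Vol\,P)\;dz[r],
\]
where $P=\conv(A\cup z\{r\})$. For $r=0$ this means $\psi(\Vol(\conv\,A))$.
\end{defi}

Whenever $P$ is the hull of some pins and of $z\{r\}$, we write $P^{(i)}$ for the same hull with $z_i$ omitted.

\begin{lem}\label{lem:cont}
$\langle A;C\rangle_{r,j}$ is jointly continuous in the pins and in $C$, for the Hausdorff distance.
\end{lem}
\begin{proof}
By Fubini's theorem, for almost every $z[r]$ no $z_i$ lies on $\partial P^{(i)}$. For such $z[r]$, the point $z_i$ is a vertex if and only if $z_i\notin P^{(i)}$, and this condition is unaffected by a small move of the pins. Moreover $C_l\to C$ implies $\1_{C_l}\to\1_C$ outside $\partial C$. Dominated convergence concludes.
\end{proof}

A \emph{frame} is a tuple $b=b[m]$ of distinct points of $\R^{d-1}$ forming the vertex set of a $(d-1)$-dimensional polytope $D=D_b$. Thus $m\geq d$, and $m=2$ when $d=2$. Let $\Compa(b)$ be the set of triples $\xi=(u[m],f,g)$, where $f,g$ are continuous concave functions on $D$ and
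\[
-g(b_i)\leq u_i\leq f(b_i),\qquad 1\leq i\leq m.
\]
This is a convex set, and $f+g\geq0$ on $D$ for each of its elements. To $\xi$ we attach
\[
A(\xi):=\big((b_i,u_i)\big)_{1\leq i\leq m},\qquad C(f,g):=\{(x,y):x\in D,\ -g(x)\leq y\leq f(x)\}.
\]

Now let $O$ be the interior of $\pi(K)$. Let $2w(x)$ be the length of the vertical chord of $K$ at abscissa $x$, and $\beta(x)$ the ordinate of its midpoint. The functions $w\pm\beta$ are concave, hence so is $w+t\beta$ for every $t\in[-1,1]$. On $O$, both $w$ and $\beta$ are continuous and $w>0$. The convex bodies
\[
K_t:=\{(x,y):x\in\pi(K),\ |y-t\beta(x)|\leq w(x)\},\qquad t\in[-1,1],
\]
have volume $1$, with $K_1=K$ and $K_0=K^\Sym$.

Denote by $\Fr_m$ the open subset of $O^m$ formed by the frames. For $b\in\Fr_m$ and $\eta$ in the box $R_b:=\prod_{i=1}^m[-w(b_i),w(b_i)]$, put
\[
\xi(\eta,t):=\big((\eta_i+t\beta(b_i))_{i\leq m},\ w+t\beta,\ w-t\beta\big)\in\Compa(b),
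\]
\begin{equation}\label{eq:GF}
G_b(\eta,t):=\big\langle A(\xi(\eta,t));\,C(w+t\beta,w-t\beta)\big\rangle_{n-m,\,k-m},\qquad F_b(t):=\int_{R_b}G_b(\eta,t)\,d\eta .
\end{equation}
Take $n$ uniform points in $K_t$. Almost surely their abscissas are distinct, and the extreme ones form a frame $b$, of some size $m$. The $m$ corresponding points are vertices of the hull, and the other $n-m$ points lie in $K_t\cap\pi^{-1}(D_b)$. Summing over the choice of the $m$ indices gives
\begin{equation}\label{eq:fib}
Q^{n,k}_{K_t}(\psi)=\sum_{m=d}^n\binom nm\int_{\Fr_m}F_b(t)\,db .
\end{equation}
Theorem \ref{theo:sym}(a) is thus reduced to the following inequality of Brunn--Minkowski type.

\begin{pro}\label{pro:lc}
For every frame $b$, every $r\geq0$ and every $j\leq r$, the map
\[
\xi=(u[m],f,g)\longmapsto\langle A(\xi);C(f,g)\rangle_{r,j}
\]
is log-concave on $\Compa(b)$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{theo:sym}(a) from Proposition \ref{pro:lc}]
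Since $\xi(\eta,t)$ is affine in $(\eta,t)$, the function $G_b$ is log-concave on $R_b\times[-1,1]$. By Pr\'ekopa's theorem, $F_b$ is log-concave. The reflection $y\mapsto-y$ shows that $G_b(-\eta,-t)=G_b(\eta,t)$, so $F_b$ is even. Therefore
\begin{equation}\label{eq:F01}
F_b(0)\geq\sqrt{F_b(1)F_b(-1)}=F_b(1),
\end{equation}
and \eqref{eq:fib} concludes.
\end{proof}

\subsection{Discretized version of the problem}

Fix a frame $b$, a non-empty finite set $I\subset D\setminus b\{m\}$, and $\eps>0$. An \emph{end} is a pair $e=(x,\sigma)$ in
\[
E:=E_0\cup E_1,\qquad E_0:=b\{m\}\times\{-1,1\},\qquad E_1:=I\times\{-1,1\},
\]
and $\bar e:=(x,-\sigma)$ is the opposite end. A vector $h\in\R^E$ defines the \emph{tips} $p_e(h):=(x,\sigma h_e)$. For $E_0\subset S\subset E$, let
\[
P_S(h):=\conv\{p_e(h):e\in S\}.
\]
The tips indexed by $S$ will serve as pins. For a polytope $P$ with $\pi(P)=D$, a point $x\in D$ and a sign $\sigma$, put
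\[
\rho_{x,\sigma}(P):=\max\{\sigma y:(x,y)\in P\},\qquad\text{and}\qquad\rho^S_e(h):=\rho_e(P_S(h))\quad(e\in E).
\]
Note that $\rho^S_e\leq\rho^E_e$, and that $\rho^S_e(h)$ depends only on the coordinates of $h$ in $S$.

\begin{lem}\label{lem:cvx}
The functions $\rho^S_e$ and $h\mapsto\Vol\,P_S(h)$ are convex, hence continuous, on $\R^E$.
\end{lem}
\begin{proof}
For $x\in D$, the number $\rho_{x,\sigma}(P_S(h))$ is the maximum of $\sigma\sum_{(x',\sigma')\in S}\lambda_{x',\sigma'}\,\sigma'h_{x',\sigma'}$ over the probability vectors $\lambda$ on $S$ with $\sum\lambda_{x',\sigma'}\,x'=x$. This is a maximum of linear forms in $h$, over a set which does not depend on $h$. The volume is $\int_D(\rho_{x,1}+\rho_{x,-1})(P_S(h))\,dx$.
\end{proof}

Let $\Omega$ be the set of $h\in\R^E$ such that
\begin{equation}\label{eq:Om}
h_e+h_{\bar e}>2\eps\quad(e\in E_0),\qquad\qquad h_e>\rho^E_e(h)-\eps\quad(e\in E).
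\end{equation}
By Lemma \ref{lem:cvx}, $\Omega$ is open and convex. Each point of $D$ is a convex combination of the $b_i$, so the first condition gives
\begin{equation}\label{eq:thick}
\rho^S_e(h)+\rho^S_{\bar e}(h)>2\eps\qquad(h\in\Omega,\ e\in E,\ E_0\subset S\subset E).
\end{equation}
With the second condition, this yields $h_e+h_{\bar e}>0$ for all $e$.

\begin{defi}
For $h\in\Omega$, the comb $\Cb(h)$ is the union over $x\in I$ of the teeth $\{x\}\times[-h_{x,-1},h_{x,1}]$, equipped with the length measure. A point $(x,y)$ of a polytope $P$ is shallow in $P$ if $\sigma y>\rho_{x,\sigma}(P)-\eps$ for some sign $\sigma$. For $E_0\subset S\subset E$, $r\geq0$ and $j\leq r$, set
\[
W^S_{r,j}(h):=\int_{\Cb(h)^r}\1\{\text{at least $j$ of the $z_i$ are shallow in }P\}\;\psi(\Vol\,P)\;dz[r],
\]
where $P=\conv(P_S(h)\cup z\{r\})$.
\end{defi}

Write $z_i=(x_i,y_i)$. A point of $P$ with abscissa $x_i$ is a convex combination of $z_i$ and of a point of $P^{(i)}$ with the same abscissa. Hence $\rho_{x_i,\sigma}(P)=\max(\sigma y_i,\rho_{x_i,\sigma}(P^{(i)}))$, and
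\begin{equation}\label{eq:sh}
z_i\text{ is shallow in }P\iff\sigma y_i>\rho_{x_i,\sigma}(P^{(i)})-\eps\ \text{ for some }\sigma.
\end{equation}

\begin{lem}\label{lem:pos}
$W^S_{r,j}$ is positive and continuous on $\Omega$.
\end{lem}
\begin{proof}
Since $P\subset P_E(h)$, a point $(x,y)$ of the comb with $y>\rho^E_{x,1}(h)-\eps$ is shallow whatever the other points are. Such points form a set of positive length by \eqref{eq:Om}, whence positivity. The threshold in \eqref{eq:sh} is continuous in $h$ and does not involve $y_i$, so the configurations in which it equals $\sigma y_i$ form a null set. Continuity follows by dominated convergence.
\end{proof}

\begin{pro}\label{pro:comb}
For all $E_0\subset S\subset E$, $r\geq0$ and $j\leq r$, the function $W^S_{r,j}$ is log-concave on $\Omega$.
\end{pro}

\begin{proof}[Proof of Proposition \ref{pro:lc} from Proposition \ref{pro:comb}]
For $\xi\in\Compa(b)$ and $x[r]\in D^r$, let $\kappa(x[r];\xi)$ be the integral of the integrand of Definition \ref{def:br} over the ordinates $y_i\in[-g(x_i),f(x_i)]$ only. It is a bounded measurable function of $x[r]$, and
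\[
\langle A(\xi);C(f,g)\rangle_{r,j}=\int_{D^r}\kappa(x[r];\xi)\,dx[r].
\]

\emph{Removing the tolerance.} Define $h=h^\eps(\xi)$, an affine function of $\xi$, by
\[
h_{b_i,\sigma}=\sigma u_i+2\eps,\qquad h_{x,1}=f(x)+2\eps,\qquad h_{x,-1}=g(x)+2\eps\qquad(x\in I).
\]
All the tips lie in the convex set $C(f+2\eps,g+2\eps)$, so $\rho^E_e(h)=h_e$ for $e\in E_1$. The same holds for $e\in E_0$, because the $b_i$ are vertices of $D$ and $h_e+h_{\bar e}=4\eps$. Thus $h^\eps(\xi)\in\Omega$, and $\xi\mapsto W^{E_0}_{r,j}(h^\eps(\xi))$ is log-concave.

Let $\eps\to0$, and let $P^{(i)}$ now be built on the pins $A(\xi)$. The threshold in \eqref{eq:sh} tends to $\rho_{x_i,\sigma}(P^{(i)})$, which differs from $\sigma y_i$ for almost all ordinates. So for almost all ordinates, and $\eps$ small enough, $z_i$ is shallow if and only if $z_i\notin P^{(i)}$, that is, if and only if it is a vertex. By dominated convergence,
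\[
W^{E_0}_{r,j}(h^\eps(\xi))\longrightarrow\Sigma_I(\xi):=\sum_{x[r]\in I^r}\kappa(x[r];\xi).
\]
Hence $\Sigma_I$ is log-concave on $\Compa(b)$, for every $I$.

\emph{Removing the comb.} Let $I$ consist of $M$ independent uniform points of $D$, and let $|D|$ be the $(d-1)$-volume of $D$. For fixed $\xi$, the variable $(|D|/M)^r\,\Sigma_I(\xi)$ has mean $\int_{D^r}\kappa+O(1/M)$ and variance $O(1/M)$, since $\kappa$ is bounded and terms which share no point are independent. It therefore converges in probability to $\langle A(\xi);C(f,g)\rangle_{r,j}$. The log-concavity inequality involves three values of $\xi$ at a time, so it passes to the limit.
\end{proof}

\section{Log-concavity, and end of the proof of Theorem \ref{theo:sym}(a)}\label{sec:lc}

We prove Proposition \ref{pro:comb}. The canonical basis of $\R^E$ is denoted $(\1_e)_{e\in E}$.

\subsection{Shortening a tooth}

\begin{lem}\label{lem:rec}
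Let $r\geq1$, $e\in E\setminus S$ and $\tau>0$. If $h$ and $h-\tau\1_e$ belong to $\Omega$, then
\[
W^S_{r,j}(h)=W^S_{r,j}(h-\tau\1_e)+r\int_0^\tau W^{S\cup\{e\}}_{r-1,j-1}(h-s\1_e)\,ds .
\]
\end{lem}
\begin{proof}
The polytope $P_S(h)$ does not depend on $h_e$. So the configurations contained in $\Cb(h-\tau\1_e)$ contribute the first term. In any other configuration some point lies in the removed piece of tooth. Among such points, consider the one closest to the tip $p_e(h)$; it is unique almost everywhere. There are $r$ choices for its index, and its position is $p_e(h')$, where $h'=h-s\1_e\in\Omega$ for some $s\in(0,\tau)$. The other $r-1$ points range freely over $\Cb(h')$, and $P$ is the hull of these points and of $P_{S\cup\{e\}}(h')$. Since $P\subset P_E(h')$, the selected point is shallow, by \eqref{eq:Om} applied to $h'$. What remains is the condition that at least $j-1$ of the others be shallow.
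\end{proof}

\subsection{The case of short teeth}

Consider the open set
\[
\Omega_S:=\{h\in\Omega:\ h_e<\rho^S_e(h)\text{ for all }e\in E\setminus S\}.
\]

\begin{lem}\label{lem:short}
For $r\geq1$ and $j\leq r$, the function $W^S_{r,j}$ is log-concave on every ball contained in $\Omega_S$.
\end{lem}
\begin{proof}
If $h\in\Omega_S$, then $h_e\leq\rho^S_e(h)$ for every $e\in E$, so the comb is contained in $P_S(h)$. Thus $P=P_S(h)$, whatever the $z_i$ are. On the tooth at $x$, the shallow points are those of the two intervals $\{y:\rho^S_e(h)-\eps<\sigma y\leq h_e\}$, $e=(x,\sigma)$. By \eqref{eq:Om} and \eqref{eq:thick},
\[
-h_{x,-1}<-\rho^S_{x,-1}(h)+\eps<\rho^S_{x,1}(h)-\eps<h_{x,1},
\]
so these intervals are non-empty, disjoint and contained in the tooth. The length of the comb and the length of its shallow part are therefore
\[
T(h)=\sum_{e\in E_1}h_e,\qquad a(h)=\sum_{e\in E_1}\big(h_e-\rho^S_e(h)+\eps\big).
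\]
Lay the comb out on $[0,T(h)]$ with the shallow part first, and sort the points. This gives
\begin{equation}\label{eq:short}
W^S_{r,j}(h)=r!\;\psi(\Vol\,P_S(h))\int_{\R^r}\1\{0\leq t_1\leq\dots\leq t_r\leq T(h),\ \ t_j\leq a(h)\}\,dt[r],
\end{equation}
where the condition on $t_j$ is absent if $j\leq0$. Since $T$ is linear and $a$ is concave (Lemma \ref{lem:cvx}), the conditions in \eqref{eq:short} define a convex set of pairs $(h,t[r])$. So the integral is log-concave in $h$, by Pr\'ekopa's theorem. The factor $\psi(\Vol\,P_S(h))$ is log-concave too, because $\log\psi$ is concave and non-increasing and $\Vol\,P_S$ is convex.
\end{proof}

Every comb can be grown from one with short teeth:

\begin{lem}\label{lem:path}
For every $h\in\Omega$ there are $L\geq0$ and $h^0,\dots,h^L\in\Omega$ such that $h^0\in\Omega_S$, $h^L=h$, and each $h^{l+1}-h^l$ is a positive multiple of some $\1_e$ with $e\notin S$.
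\end{lem}
\begin{proof}
We have $h_e>\rho^E_e(h)-\eps\geq\rho^S_e(h)-\eps$ for every $e$. Choose $\delta\in(0,\eps)$ such that $h_e>\rho^S_e(h)-\eps+\delta$ for every $e$, and put
\[
h^0_e=h_e\quad(e\in S),\qquad h^0_e=\rho^S_e(h)-\eps+\delta\quad(e\notin S).
\]
For $e\notin S$, \eqref{eq:thick} gives $-\rho^S_{\bar e}(h)<h^0_e<\rho^S_e(h)$, so that $p_e(h^0)\in P_S(h)$. Hence $P_E(h^0)=P_S(h^0)=P_S(h)$, and $h^0_e>\rho^S_e(h)-\eps=\rho^E_e(h^0)-\eps$ for all $e$. The coordinates in $E_0$ have not changed. Thus $h^0\in\Omega_S$.

The segment $[h^0,h]$ is a compact subset of the open set $\Omega$, and $h-h^0$ is positive outside $S$ and zero on $S$. Cut the segment into small equal steps, and within each step raise the coordinates one at a time. If the steps are small enough, all the points visited lie in $\Omega$.
\end{proof}

\subsection{Propagation of log-concavity}

We say that a function is \emph{log-concave near $h$} if it is log-concave on some open ball centred at $h$.

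\begin{lem}\label{lem:prop}
Let $\Phi$ and $\Phi_1$ be positive continuous functions on $\Omega$, with $\Phi_1$ log-concave, and let $v\in\R^E$. Assume that, whenever $\tau>0$ and $h,\,h-\tau v\in\Omega$,
\begin{equation}\label{eq:J}
\Phi(h)=\Phi(h-\tau v)+J(h,\tau),\qquad\text{where }J(h,\tau):=\int_0^\tau\Phi_1(h-sv)\,ds .
\end{equation}
For any such $h$ and $\tau$, if $\Phi$ is log-concave near $h-\tau v$, then it is log-concave near $h$.
\end{lem}
\begin{proof}
Let $U\subset\Omega$ be an open ball centred at $h-\tau v$ on which $\Phi$ is log-concave. By \eqref{eq:J}, $\Phi$ is strictly increasing in the direction $v$. So $\theta:=\Phi(h-\tau v)/\Phi(h)$ lies in $(0,1)$. Choose $0<\tau_-<\tau<\tau_+$ with $h-\tau_\pm v\in U$. The conditions
\[
h'-\tau_\pm v\in U,\qquad\Phi(h'-\tau_+v)<\theta\,\Phi(h')<\Phi(h'-\tau_-v)
\]
hold at $h'=h$, hence for all $h'$ in an open ball $U'\subset\Omega$ centred at $h$. By Pr\'ekopa's theorem, $J$ is log-concave on $U'\times(\tau_-,\tau_+)$.

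Take $h^0,h^1\in U'$ and $\lambda\in(0,1)$. By the intermediate value theorem there are $\tau_0,\tau_1\in(\tau_-,\tau_+)$ which split $\Phi(h^0)$ and $\Phi(h^1)$ in the same proportions:
\[
\Phi(h^i-\tau_iv)=\theta\,\Phi(h^i),\qquad J(h^i,\tau_i)=(1-\theta)\,\Phi(h^i),\qquad i=0,1.
\]
The points $h^i-\tau_iv$ lie in $U$, by convexity of $U$. Put $h^\lambda=(1-\lambda)h^0+\lambda h^1$, $\tau_\lambda=(1-\lambda)\tau_0+\lambda\tau_1$ and $\mu=\Phi(h^0)^{1-\lambda}\Phi(h^1)^\lambda$. The log-concavity of $\Phi$ on $U$ and that of $J$ give
\[
\Phi(h^\lambda)=\Phi(h^\lambda-\tau_\lambda v)+J(h^\lambda,\tau_\lambda)\geq\theta\mu+(1-\theta)\mu=\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:comb}]
We argue by induction on $r$, for all $S$ and $j$ simultaneously. For $r=0$ the function is $\psi(\Vol\,P_S(h))$, which is log-concave, as seen in the proof of Lemma \ref{lem:short}.

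Let $r\geq1$ and $h\in\Omega$, and take the sequence $h^0,\dots,h^L$ of Lemma \ref{lem:path}. By Lemma \ref{lem:short}, $\Phi:=W^S_{r,j}$ is log-concave near $h^0$. For $e\notin S$, the function $\Phi_1:=r\,W^{S\cup\{e\}}_{r-1,j-1}$ is log-concave on $\Omega$ by induction. Lemmas \ref{lem:pos} and \ref{lem:rec} show that Lemma \ref{lem:prop} applies with $v=\1_e$. Using it $L$ times, we find that $\Phi$ is log-concave near $h$. So $\log\Phi$ is locally concave on the open convex set $\Omega$, hence concave.
\end{proof}

This completes the proofs of Proposition \ref{pro:lc} and of Theorem \ref{theo:sym}(a).

\section{The equality case: proof of Theorem \ref{theo:sym}(b)}\label{sec:eq}

In this section $\psi=1$, $d+2\leq k\leq n$ and $Q^{n,k}_{K_1}=Q^{n,k}_{K_0}$. It suffices to show that $\beta$ is affine on $O$. Indeed, the interior of $K$ is then invariant under the affine reflection $(x,y)\mapsto(x,2\beta(x)-y)$, and so is its closure $K$.

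We use the equality case of the Pr\'ekopa--Leindler inequality, due to Dubuc \cite{Dub}, in the following form. Let $\phi_{-1},\phi_0,\phi_1\geq0$ be functions on $\R^m$ with the same finite positive integral, such that $\phi_0(\frac{p+q}2)^2\geq\phi_{-1}(p)\phi_1(q)$ for all $p,q$. Then each of $\phi_{-1},\phi_1$ coincides almost everywhere with a translate of $\phi_0$.

\begin{lem}\label{lem:rigid}
For every $m\leq n$, $b\in\Fr_m$ and $\eta\in R_b$, the function $t\mapsto G_b(\eta,t)$ is constant on $[-1,1]$.
\end{lem}
\begin{proof}
By \eqref{eq:fib} and \eqref{eq:F01}, $F_b(-1)=F_b(0)=F_b(1)$ for almost every $b\in\Fr_m$. Lemma \ref{lem:cont} extends this to every $b$.

Next, $G_b(\eta,t)>0$ when $\eta$ is interior to $R_b$. To see this, take $\delta>0$ small. The strictly concave function $w(x)+t\beta(x)-\delta(1+|x|^2)$ then passes above the pins, and its graph over $D_b$ is interior to $K_t$. Any $n-m$ distinct points of this graph, over the interior of $D_b$, are all vertices of $P$, and they remain so after a small perturbation.

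Apply Dubuc's theorem to $\phi_t=G_b(\cdot,t)\1_{R_b}$, $t\in\{-1,0,1\}$. These three functions have the same compact support $R_b$, so the translations are trivial. By continuity the three functions coincide on $R_b$. For $\eta$ interior to $R_b$, the concave function $t\mapsto\log G_b(\eta,t)$ thus takes the same value at $-1$, $0$ and $1$, and is constant. Continuity gives the result for all $\eta\in R_b$.
\end{proof}

\subsection{Equality: Case $d\geq3$}

Take $m=k-1\geq d+1$ and $r=n-m\geq1$, and let $b\in\Fr_m$. In \eqref{eq:GF} we then ask for at least one vertex among the free points. Up to a null set, this fails exactly when they all lie in the hull of the pins. For $\eta=0$ we get
\[
G_b(0,t)=\Big(2\int_{D_b}w\Big)^r-\Big(\Vol\,\conv\{(b_i,t\beta(b_i)):i\leq m\}\Big)^r.
\]
The last volume vanishes at $t=0$, hence at $t=1$ by Lemma \ref{lem:rigid}. So the points $(b_i,\beta(b_i))$ lie in a hyperplane. It is not vertical, since the $b_i$ affinely span $\R^{d-1}$. Thus $\beta$ agrees with an affine function on each frame of size $m$.

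Let $x\in O$, and take a small sphere of $\R^{d-1}$ contained in $O$ and passing through $x$. Since $d-1\geq2$ and $m-1\geq d$, this sphere contains $m-1$ further distinct points $b_1,\dots,b_{m-1}$ which affinely span $\R^{d-1}$. Then $(b_1,\dots,b_{m-1},x')$ is a frame for all $x'$ near $x$. So near $x$, the function $\beta$ equals the affine function determined by its values at $b_1,\dots,b_{m-1}$. Being locally affine on the connected set $O$, it is affine.

\subsection{Equality: Case $d=2$}

Frames now have two points. Put $r=n-2$ and $j=k-2$, so that $2\leq j\leq r$. Suppose that $\beta$ is affine in no neighbourhood of some $x_0\in O$. Then there are intervals $[b_1,b_2]$, contained in arbitrarily small neighbourhoods of $x_0$, with the following property: if $\ell$ is the affine function equal to $\beta$ at $b_1$ and $b_2$, then $\gamma:=\beta-\ell$ does not vanish on $(b_1,b_2)$. Indeed, subtract from $\beta$ its chord over a small interval around $x_0$, and take a connected component of the set where the difference is not zero.

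Put both pins at the top, that is, take $\eta=(w(b_1),w(b_2))$, and apply the shear $(x,y)\mapsto(x,y-t\ell(x))$. We obtain
\[
G_b(\eta,t)=\langle A;C_t\rangle_{r,j},\qquad A=\big((b_1,w(b_1)),(b_2,w(b_2))\big),\qquad C_t=C(w+t\gamma,w-t\gamma),
\]
where the pins no longer depend on $t$. We show that this is not constant in $t$ when the interval is close enough to $x_0$, in contradiction with Lemma \ref{lem:rigid}.

Let $\chi(z[r])$ be the indicator in Definition \ref{def:br}, and $\Gamma(z):=\int_{C_0^{r-1}}\chi(z,z_2,\dots,z_r)\,dz_2\cdots dz_r$. Let $Z_2,\dots,Z_r$ be independent and uniform in $C_0$, and set
\[
\Lambda(z):=\PP\big(\text{at least $j-1$ of $Z_2,\dots,Z_r$ are vertices of }\conv(A\cup\{z,Z_2,\dots,Z_r\})\big).
\]
The function $\Lambda$ is continuous, by Lemma \ref{lem:cont} with $z$ as a third pin. We have $\Gamma\leq\Vol(C_0)^{r-1}\Lambda$ everywhere. Equality holds outside $C_0$, since there $z$ is always a vertex.

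Let $t\to0$ with the sign for which $t\gamma>0$. The function $\1_{C_t}-\1_{C_0}$ equals $1$ on a strip of height $|t\gamma|$ just above $C_0$, equals $-1$ on a strip of the same height along the bottom of $C_0$, and vanishes elsewhere. Expanding $\prod_i\1_{C_t}(z_i)$ and using the symmetry of $\chi$, we get
\[
\langle A;C_t\rangle_{r,j}-\langle A;C_0\rangle_{r,j}=r\int(\1_{C_t}-\1_{C_0})\,\Gamma+O(t^2).
\]
Consequently
\begin{equation}\label{eq:der}
\liminf\frac{G_b(\eta,t)-G_b(\eta,0)}{|t|}\geq r\,\Vol(C_0)^{r-1}\int_{b_1}^{b_2}|\gamma(x)|\,\big[\Lambda(x,w(x))-\Lambda(x,-w(x))\big]\,dx .
\end{equation}

It remains to see that the bracket is positive. Write $x=b_1+s(b_2-b_1)$ and divide the ordinates by $w(x_0)$. As $b_1,b_2\to x_0$, the set $C_0$ tends to the rectangle $[0,1]\times[-1,1]$, and the pins tend to $(0,1)$ and $(1,1)$. Let $\Lambda_0$ be the function $\Lambda$ of this limit. By Lemma \ref{lem:cont} and compactness, the bracket tends to the continuous function $\Lambda_0(s,1)-\Lambda_0(s,-1)$, uniformly in $s\in[0,1]$.

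The point $(s,1)$ lies on the segment between the pins, so adding it changes nothing. Adding $(s,-1)$ can only destroy vertices among $Z_2,\dots,Z_r$. With positive probability, these $r-1$ points are in convex position with the two pins and lie inside the triangle $(0,1),(1,1),(s,-1)$. On this event the count drops from $r-1\geq j-1$ to $0<j-1$. Hence $\Lambda_0(s,1)>\Lambda_0(s,-1)$ for every $s\in[0,1]$. The right side of \eqref{eq:der} is therefore positive for intervals close enough to $x_0$, which is the desired contradiction.

So $\beta$ is locally affine, hence affine, on $O$. This ends the proof of Theorem \ref{theo:sym}.

\section{Considerations on the model with a floor}\label{sec:floor}

Log-concavity also gives lower bounds, when the domain can be written as a mixture of simpler ones. Here is an instance, in the planar model with a floor studied in \cite{MM}. Let $f\geq0$ be continuous and concave on $[0,1]$, with $\int_0^1f=1$. Take $n$ independent uniform points in $C(f,0)$. Let $N^n_f$ be the number of them which are vertices of the hull that they form with $(0,0)$ and $(1,0)$.

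For $c\in[0,1]$, let $f_c$ be the function for which $C(f_c,0)$ is the triangle $(0,0),(1,0),(c,2)$. These triangles differ by shears fixing the floor. So the variables $N^n_{f_c}$ have a common law, that of a variable $N^n_\triangle$. It was computed by Buchta \cite{Bu2}.

\begin{cor}
For every such $f$ and all $1\leq k\leq n$, $\ \PP(N^n_f\geq k)\geq\PP(N^n_\triangle\geq k)$.
\end{cor}
\begin{proof}
With $\psi=1$ and $A=((0,0),(1,0))$, we have $\PP(N^n_f\geq k)=\langle A;C(f,0)\rangle_{n,k}$. This is log-concave in $f$, by Proposition \ref{pro:lc}. A piecewise affine $f$ is a combination, with non-negative coefficients, of $f_0$, $f_1$ and the $f_c$ at its break points: match the two boundary values and the jumps of the slope. The coefficients add up to $1$, since all these functions have integral $1$. This proves the inequality for piecewise affine $f$. The general case follows by uniform approximation and Lemma \ref{lem:cont}.
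\end{proof}

For $k=n$ this is the lower bound conjectured in \cite{MM}, in the case of domains lying vertically above their floor.

\end{document}
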